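\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\pf{\noindent\textbf{Proof}\quad}
\newcommand{\pfof}[1]{\bigskip\noindent\textbf{Proof of #1}\par\noindent}
\def\bsq{\ \ensuremath{\blacksquare}\medskip}
\def\n{\noindent}
\def\ZZ{{\mathbf Z}}
\def\RR{{\mathbf R}}
\def\GG{{\mathbb G}}
\def\M{{\mathcal M}}
\def\N{{\mathcal N}}
\def\B{{\mathcal B}}
\def\Ga{\Gamma}
\def\La{\Lambda}
\def\ga{\gamma}
\def\la{\lambda}
\def\Tlp{Property~$(T_{\ell_p})$}
\def\PT{Property~$(T)$}
\def\Ptau{Property~$(\tau)$}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Aut}{Aut}

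\begin{document}

\title{On irreducible lattices with Property $(T_{\ell_p})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1<p<\infty$, $p\neq2$, and let $\Ga$ be an irreducible lattice in a
product $G_1\times G_2$, where $G_2$ is connected and minimally almost
periodic. Bekka and Olivier proved that $\Ga$ has \Tlp\ if $G_1$ is a
Kazhdan group. We show that $\Ga$ has \Tlp\ if and only if $G_1$ has \Tlp.
We also show that all $S$-arithmetic groups of higher rank over number
fields have \Tlp.

In particular, irreducible lattices in higher rank semisimple Lie groups
have Properties FM and FW, as conjectured by Cornulier, and they have
\Ptau. The same method gives character rigidity for higher rank arithmetic
groups, including the cocompact lattices in products of rank one groups.
\end{abstract}
\maketitle

\section{Introduction}

An irreducible lattice in $SL_2(\RR)\times SL_2(\RR)$ does not have
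Kazhdan's \PT, although it behaves in many ways like a Kazhdan group. In
this article, we show that the failure of \PT\ for such lattices cannot be
detected by their actions on sets.

Throughout, locally compact groups are second countable and $1<p<\infty$,
$p\ne2$. Following \cite{BFGM}, a locally compact group $G$ has \Tlp\ if, in
every continuous representation of $G$ by linear isometries of $\ell_p$, the
canonical complement of the invariant vectors contains no sequence of almost
invariant vectors. Bekka and Olivier \cite[Theorems 2 and 4]{BO} showed that
this property implies the following one, and is equivalent to it when $G$ is
discrete:
\begin{quote}
(QR) In $\bigoplus_\La\ell_2(G/\La)$, where $\La$ runs over the open
subgroups of $G$, there is no sequence of almost invariant vectors
orthogonal to the invariant vectors.
\end{quote}
For a finitely generated group, (QR) says that all Schreier graphs, finite or
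infinite, expand uniformly. It is the conjunction of Lubotzky's \Ptau, which
is (QR) for subgroups of finite index, and of Property FM: every action on a
set with an invariant mean has a finite orbit.

A lattice in $G_1\times G_2$ is called \emph{irreducible} if both of its
projections are dense. A group is \emph{minimally almost periodic} if all its
finite dimensional unitary representations are trivial. Theorem~12 in
\cite{BO} establishes \Tlp\ for the lattices below when $G_1$ has \PT. Our
first result replaces this assumption by a necessary and sufficient one.

\begin{theorem}\label{Theo1}
Let $G_1$ and $G_2$ be locally compact groups, with $G_2$ connected and
minimally almost periodic. For an irreducible lattice $\Ga$ in
$G_1\times G_2$, the following are equivalent.

\n (i) $\Ga$ has \Tlp.

\n (ii) $G_1$ has \Tlp.
\end{theorem}

Condition (ii) holds for every connected group with compact abelianization
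\cite[Corollary 3]{BO}. Recall that a group has Property FW if each of its
actions on a CAT(0) cube complex, of finite or infinite dimension, has a
fixed point.

\begin{corollary}\label{Cor-Lie}
Let $G$ be a connected semisimple Lie group with no compact factor and at
least two simple factors. Let $\Ga$ be a lattice in $G$ such that $\Ga S$ is
dense for every simple factor $S$. Then $\Ga$ has Properties $(T_{\ell_p})$,
$(\tau)$, FM and FW.
\end{corollary}

\begin{remark}
(i) The assertions on FW and FM are Conjectures 1.9 and 1.10 of Cornulier
\cite{Cor-FM}, who proved them when some factor has \PT. Without such a
factor, FW was known for some non-cocompact lattices (see \cite{Cor-FM}), and
fixed point theorems were known for restricted classes of actions on cube
complexes \cite{CFI,Zhao}.

\n (ii) To our knowledge, \Ptau\ was known only in the presence of a Kazhdan
factor \cite{LZ}, or as a consequence of the congruence subgroup property.
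The latter is open for the norm one groups of quaternion division algebras
(see \cite{Rap}), and we do not use it.
\end{remark}

The next result also covers lattices in totally disconnected groups. Let
$\GG$ be an absolutely almost simple group over a number field $F$, and let
$\Sigma$ be a finite set of places of $F$ containing the archimedean ones. If
$\sum_{v\in\Sigma}\operatorname{rank}_{F_v}\GG\geq2$, we call the
$\Sigma$-arithmetic subgroups of $\GG(F)$ \emph{arithmetic groups of higher
rank}.

\begin{theorem}\label{Theo2}
Every arithmetic group of higher rank has \Tlp.
\end{theorem}

\begin{example}
(i) The groups $SL_2(\ZZ[\sqrt2])$ and $SL_2(\ZZ[1/l])$, for $l$ prime, have
\Tlp. Property FM for the first one answers a question of Glasner and Monod
\cite[4.I]{GM}.

\n (ii) Theorem~\ref{Theo2} applies to the quaternionic cocompact lattices in
$SL_2(\RR)\times SL_2(\RR)$ and in
$SL_2(\mathbf Q_l)\times SL_2(\mathbf Q_{l'})$. Like the groups in (i), they
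have the Haagerup property.
\end{example}

Our method applies to a second class of representations. Call a unitary
representation on a separable Hilbert space \emph{tracial} if it generates a
finite von Neumann algebra.

\begin{theorem}\label{Theo3}
Let $\Ga$ be an arithmetic group of higher rank. Every tracial representation
of $\Ga$ with almost invariant vectors has a non-zero invariant vector.
\end{theorem}

A \emph{character} of $\Ga$ is an extreme point of the set of normalized,
conjugation invariant, positive definite functions on $\Ga$.

\begin{corollary}\label{Cor-Char}
A character of an arithmetic group of higher rank either vanishes outside the
centre or is the normalized trace of a finite dimensional representation.
\end{corollary}

\begin{remark}
(i) Corollary~\ref{Cor-Char} was known when some factor has \PT\ (see
\cite{BBHP,BBH}), for $SL_2$ \cite{PT}, and for non-cocompact lattices
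\cite{DGGHL}. We deduce it from Theorem~\ref{Theo3} and the dichotomy proved
in \cite{BBHP,BBH}. The relation between character rigidity and spectral gap
properties of this kind is studied in \cite{DV}.

\n (ii) We do not obtain Theorems~\ref{Theo2} and \ref{Theo3} over function
fields. Proposition~\ref{Pro-Main} below holds in every characteristic, but
we verify its hypothesis with Clozel's theorem \cite{Clozel}, which concerns
number fields. Non-linear lattices in products of trees are not covered
either.
\end{remark}

Section~\ref{S:Est} states the main proposition and gives the estimates it
rests on, and Section~\ref{S:Main} proves it. Arithmetic groups are treated
in Section~\ref{S:Arith}. Theorem~\ref{Theo1} and its corollary are proved in
Section~\ref{S:Theo1}.

The idea is that a vector which is almost invariant under $G_1$ yields, by
translation under $G_2$, many nearly orthogonal vectors of the same kind. A
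Hilbert--Schmidt estimate limits the number of those which can have mass in a
given compact set. Playing a multiplicity against a trace bound is the method
of Sarnak and Xue \cite{SX}; related arguments for irreducible lattices and
for dense subgroups appear in \cite{KS,BISG}. The use of a commuting factor
in place of \PT\ goes back to Margulis \cite[Chap.~IV]{Margulis}. It was
developed by Bader, Gelander and Levit \cite{BGL}, who proved that confined
subgroups of higher rank lattices have finite index.

The closest work is that of Machado and Yifrach \cite{MY}, who recently
proved the Stuck--Zimmer conjecture for irreducible lattices in semisimple
Lie groups. They too move an almost invariant vector along a split torus in
the other factor and follow its mass. Their gap is obtained for almost every
stabilizer of a probability preserving action. Ours holds for all subgroups,
with a single constant.

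\section{Representations of a product with a semisimple factor}\label{S:Est}

We write $\la_{G/\La}$ for the quasi-regular representation on $L_2(G/\La)$,
and $L_2^0$ for the space of functions with integral zero.

Let $\pi$ be a unitary representation of $G$ and $N$ a closed normal
subgroup. Let $\pi^N$ be the subrepresentation on the $N$-invariant vectors
and $P_N$ the corresponding projection. We say that $N$ is \emph{rigid} for
$\pi$ if $\|\xi_n-P_N\xi_n\|\to0$ for every sequence $(\xi_n)$ of almost
$G$-invariant unit vectors. Equivalently, the complement of $\pi^N$ has no
almost invariant vectors. If $N$ and $N'$ are rigid, so is $\overline{NN'}$,
since $P_N$ and $P_{N'}$ commute. If $N$ is rigid for $\pi$ and $N'\supset N$
is rigid for $\pi^N$, then $N'$ is rigid for $\pi$.

A group is \emph{of semisimple type} if it is a finite product of factors of
the following two kinds: connected non-compact simple Lie groups, with
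arbitrary centre, and groups of rational points of simply connected, almost
simple, isotropic groups over non-archimedean local fields.

\begin{proposition}\label{Pro-Main}
Let $G=G_1\times G_2$ be unimodular, with $G_2$ of semisimple type, and let
$Q$ be a closed subgroup of finite covolume. Assume that $L_2^0(G/Q)$ has no
almost $G_1$-invariant vectors.

\n (i) If $Q$ is discrete and $\sigma$ is a tracial representation of $Q$,
then $\Ind_Q^G\sigma$ has no almost $G_1$-invariant vectors orthogonal to the
$G_2$-invariant vectors.

\n (ii) $G_2$ is rigid for $\bigoplus_i\la_{G/\La_i}$, for every family
$(\La_i)$ of open subgroups of $Q$.
\end{proposition}

It suffices to prove both conclusions with $G_2$ replaced by one of its
simple factors $S$. We fix $G$, $Q$ and $S$ until the end of
Section~\ref{S:Main}, and make some choices which depend only on them.

There is a non-trivial homomorphism $H\to S$, where $H$ is the universal
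cover of $SL_2(k)$ with $k=\RR$ if $S$ is a Lie group, and $H=SL_2(k)$ if $S$
is defined over the non-archimedean field $k$. We let $H$ act through this
homomorphism. By the Mautner phenomenon, $H$-invariant vectors in unitary
representations of $S$ are $S$-invariant (see \cite[I.1.6, II.3]{Margulis}
and \cite{HM}). The kernel $Z_H$ of $H\to SL_2(k)$ is mapped to the centre
$Z(G)$ of $G$, since finite dimensional representations of $H$ factor through
$SL_2(k)$. Set
$$
u(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad
a(t)=\begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix},\qquad U=u(k).
$$
When $k=\RR$, we take $t>0$ and lift these one-parameter groups to $H$. Let
$|\cdot|$ be the normalized absolute value of $k$. Fix $t_0$ with
$0<|t_0|\le1/4$ and put $a=a(t_0)$.

Let $\B(r)\subset G_2$ be the product of the following sets: in a Lie factor,
the open ball of radius $r$ about $e$ for a left invariant Riemannian metric;
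in a non-archimedean factor, the set $\{g:\|g-1\|<r\}$ for a fixed matrix
realization. The Haar measure of $\B(r)$ is at least a constant times a power
of $r$ for $r\le1$. For $g$ in a given compact set, we have
$g^{-1}\B(r)g\subset\B(\kappa r)$ with a fixed $\kappa$. Hence there are
$A>1$ and probability densities $\beta_n\in C_c(G_2)$, supported in $\B(1)$,
such that, for $n\ge1$,
\begin{equation}\label{e:beta}
\|\beta_n\|_\infty\le A^n,\qquad
g^{-1}(\operatorname{supp}\beta_n)\,g\subset\B(2^{-n})
\quad\text{for }g=u(b)a^n,\ |b|\le1.
\end{equation}
A \emph{test function} is a function $\psi\in C_c(G_2)$ which is smooth in
the real variables and locally constant in the others. In every unitary
representation $\pi$, it satisfies $\|(1-\pi(g))\pi(\psi)\|\le C_\psi r$ for
$g\in\B(r)$.

By the assumption on $G_1$, there is a symmetric probability density
$\mu\in C_c(G_1)$ which acts on $L_2^0(G/Q)$ with norm $\rho<1$ (see
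\cite[G.4]{BHV}). Replacing $\mu$ by $\mu*\mu$, we can assume that $\pi(\mu)$
is always a positive operator. Choose an integer $m\geq 1$ and then
$s\in(0,1)$ with
$$
\rho^{2m}A\le1,\qquad s^{-2m}\le2,\qquad\text{and set}\quad
\Phi_n=\mu^{*(mn+1)}\otimes\beta_n\in C_c(G).
$$

Let $\La$ be an open subgroup of $Q$. We normalize the invariant measures so
that $G/Q$ has volume one and the covering $G/\La\to G/Q$ locally preserves
the measure. For $\Phi\in C_c(G)$ and $f\in L_2(G/\La)$, the function
$\la_{G/\La}(\Phi)f$ is continuous, and its value at $x$ is
$\int fK_x^\Phi$, where
$$
K^\Phi_{g\La}(g'\La)=\int_\La\Phi(g\ga g'^{-1})\,d\ga .
$$

\begin{lemma}\label{Lem-Kernel}
For every compact subset $\Omega$ of $G/\La$, the integrals
$\int_{z\Omega}\|K_x^{\Phi_n}\|_2^2\,dx$ are bounded independently of
$n\geq 1$ and $z\in Z(G)$.
\end{lemma}

\pf As $K^\Phi_{zx}$ is a translate of $K_x^\Phi$, we can take $z=e$. Summing
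the non-negative function $K_x^{\Phi_n}$ over the fibres of $G/\La\to G/Q$
gives the corresponding kernel on $G/Q$, and does not decrease the
$L_2$-norm. So it suffices to bound $\|K_x^{\Phi_n}\|_2$ uniformly for
$x\in\Omega$ when $\La=Q$.

Let $f_n=K_x^{\mu\otimes\beta_n}$. This is a probability density on $G/Q$.
The functions $\mu\otimes\beta_n$ are supported in a fixed compact set, so
$\|f_n\|_2^2\le\|f_n\|_\infty\le C_\Omega A^n$. Since
$K_x^{\Phi_n}=\la_{G/Q}(\mu)^{mn}f_n$, we obtain
$$
\|K_x^{\Phi_n}\|_2^2\le1+\rho^{2mn}\|f_n\|_2^2\le1+C_\Omega.\ \blacksquare
$$

For the rest of this section, $\pi$ is a unitary representation of $G$ and
$\N$ is a von Neumann algebra containing $\pi(G)$, with a faithful normal
semifinite trace $\Tr$. Write $\|T\|_2^2=\Tr(T^*T)$. Given $b_0\in k$ and a
probability density $\alpha\in C_c(k^*)$, supported in $t>0$ if $k=\RR$, set
$$
D=(\pi(u(b_0))-1)\int\alpha(t)\,\pi(a(t))\,dt.
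$$
The following lemma is a form of the classical square integrability of the
representations of the $ax+b$ group.

\begin{lemma}\label{Lem-Average}
There is a constant $C$ such that, for all $n\ge1$ and all $T,B\in\N$ with
$\|T\|_2<\infty$,
$$
\int_{|b|\le1}\|T\pi(u(b)a^n)DB\|_2^2\,db\le C\,4^{-n}\,\|T\|_2^2\,\|B\|^2.
$$
\end{lemma}

\pf Write $\pi(u(b))=\int_k\chi(b\xi)\,dE(\xi)$, where $\chi$ is a
non-trivial character of $k$ and $E$ is a projection valued measure. Then
$E(I)\pi(a(t))=\pi(a(t))E(t^2I)$. We first show that
\begin{equation}\label{e:spread}
\|E(I)D\|^2\le Cr^{1/2}\quad\text{for every Borel set $I$ of diameter at
most $r$.}
\end{equation}
Let $v$ be a unit vector with spectral measure $E_v$. By convexity,
$$
\|E(I)Dv\|^2\le\int_k\int\alpha(t)\,|\chi(b_0t^{-2}\xi)-1|^2\,
\mathbf 1_I(t^{-2}\xi)\,dt\,dE_v(\xi).
$$
The integrand vanishes for $\xi=0$. Fix $\xi\ne0$. For $t$ in the support of
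$\alpha$, we have
$|\chi(b_0t^{-2}\xi)-1|^2\le C\min(1,|\xi|^2)\le C|\xi|^{1/2}$. If $t,t'$ lie
in this support and $t^{-2}\xi,\ t'^{-2}\xi\in I$, then
$|t-t'|\,|t+t'|\le Cr/|\xi|$. So the set of such $t$ has measure at most
$C(r/|\xi|)^{1/2}$. The inner integral is therefore at most $Cr^{1/2}$, which
proves \eqref{e:spread}.

Choose an integrable function $\omega\ge0$ on $k$, with $\omega\ge1$ on the
unit ball, whose Fourier transform is supported in a ball $|\xi|\le R$. A
rescaled Fej\'er kernel will do for $k=\RR$, and the indicator function of
the unit ball otherwise. Partition $k$ into unit intervals, or closed unit
balls, $I_j$. Set
$$
Y_j(b)=T\pi(u(b))E(I_j)\pi(a^n)DB .
$$
We view $Y_j$ as an element of the Hilbert space of $L_2(\N)$-valued
functions which are square integrable for $\omega\,db$. In this space,
$\sum_jY_j$ converges to $b\mapsto T\pi(u(b)a^n)DB$. Taking Riemann sums for
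the spectral integral, we see that $Y_j$ is a limit of finite sums of
functions $\chi(b\xi)X$, with $\xi\in I_j$ and $X\in L_2(\N)$. Hence
$Y_i\perp Y_j$ when $I_i$ and $I_j$ are at distance more than $R$. It follows
that $\|\sum_jY_j\|^2\le C\sum_j\|Y_j\|^2$.

Finally, $E(I_j)$ commutes with $\pi(u(b))$, so \eqref{e:spread} gives
$$
\|Y_j(b)\|_2^2\le\|TE(I_j)\|_2^2\,\|E(t_0^{2n}I_j)D\|^2\,\|B\|^2
\le C4^{-n}\|TE(I_j)\|_2^2\,\|B\|^2 .
$$
Since $\sum_j\|TE(I_j)\|_2^2=\|T\|_2^2$, the lemma follows.\bsq

Let $P$ be the spectral projection of $\pi(\mu)$ for the interval $[s,1]$.
Both $\pi(\mu)$ and $P$ commute with $\pi(G_2)$.

\begin{lemma}\label{Lem-Escape}
Let $\psi$ be a test function, let $B\in\N$ with $\|B\|_2<\infty$, and set
$Y=D\pi(\mu\otimes\psi)PB$. There is a constant $C$ such that, for every
projection $q\in\N$ and every $n\ge1$,
$$
\int_{|b|\le1}\|q\,\pi(u(b)a^n)Y\|_2^2\,db
\le C\,2^{-n}\bigl(1+\|q\,\pi(\Phi_n)\|_2^2\bigr).
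$$
\end{lemma}

\pf Let $g=u(b)a^n$ with $|b|\le1$. We have $D\pi(\psi)=\pi(\psi')$ for a
test function $\psi'$. By \eqref{e:beta}, therefore,
$$
\|(1-\pi(\beta_n))\pi(g)Y\|_2
\le\sup_{g'\in\B(2^{-n})}\|(1-\pi(g'))\pi(\psi')\|\,\|B\|_2\le C2^{-n}.
$$
On the other hand, $PB=\pi(\mu)^{mn}B_n$ for some $B_n\in\N$ with
$\|B_n\|^2\le s^{-2mn}\|B\|^2\le2^n\|B\|^2$. Thus
$$
q\,\pi(\beta_n)\pi(g)Y=q\,\pi(\Phi_n)\,\pi(g)\,D\,\pi(\psi)B_n .
$$
It remains to apply Lemma~\ref{Lem-Average} to the operators $q\,\pi(\Phi_n)$
and $\pi(\psi)B_n$.\bsq

\section{Proof of Proposition~\ref{Pro-Main}}\label{S:Main}

Lemmas~\ref{Lem-Kernel} and \ref{Lem-Escape} together say that mass leaves
every compact set at a fixed exponential rate. This is impossible in finite
volume. In infinite volume, it will force a spectral gap for $H$.

\medskip
\n (i) Let $\M=\sigma(Q)''$, with a faithful normal tracial state $\tau$, and
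let $\pi=\Ind_Q^G\sigma$. After choosing a Borel fundamental domain for $Q$,
we have $\pi(G)\subset\N=B(L_2(G/Q))\,\overline\otimes\,\M$. We equip $\N$
with the tensor product of the usual trace and $\tau$. The operator
$\pi(\Phi_n)$ has the $\M$-valued kernel
$\sum_{\ga\in Q}\Phi_n(g\ga g'^{-1})\sigma(\ga)$, whose norm is at most
$K^{\Phi_n}_{gQ}(g'Q)$. By Lemma~\ref{Lem-Kernel}, the sequence
$\|\mathbf 1_\Omega\pi(\Phi_n)\|_2$ is bounded for every compact
$\Omega\subset G/Q$.

Let $Y$ be as in Lemma~\ref{Lem-Escape}. The formula
$\eta(\Omega)=\|\mathbf 1_\Omega Y\|_2^2$ defines a finite, absolutely
continuous measure on $G/Q$. Take $\Omega$ compact with complement of
sufficiently small volume. Then
$$
\|\mathbf 1_\Omega\pi(g)Y\|_2^2=\eta(g^{-1}\Omega)\ge\tfrac12\|Y\|_2^2
\qquad\text{for all } g\in G.
$$
Letting $n\to\infty$ in Lemma~\ref{Lem-Escape}, we get $Y=0$.

This holds for all $B$, $\psi$, $\alpha$ and $b_0$. Letting $\psi$ and
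$\alpha$ run through approximate identities, we see that $U$ acts trivially
on the range of $P$. This range is $H$-invariant and the conjugates of $U$
generate $H$. So it consists of $H$-invariant, and hence $S$-invariant,
vectors. Therefore $\|\pi(\mu)\|\le s<1$ on the complement of $\pi^S$.

\medskip
\n (ii) Let $\La$ be an open subgroup of $Q$, and set $X=G/\La$ and
$\pi=\la_{G/\La}$. Let $V$ be the space of vectors in the range of $P$ which
are orthogonal to the $S$-invariant vectors. It is invariant under $G_2$ and
$\pi(\mu)$. If $V=0$, then $\|\pi(\mu)\|\le s$ on the complement of $\pi^S$.
It is therefore enough to show that any direct sum of spaces $L_2(G/\La)$
with $V\ne0$ has no almost $H$-invariant vectors.

Assume that $V\neq0$. Let $W\subset V$ be the set of all functions
$\pi(\mu\otimes\psi)v$, with $v\in V$ and $\psi$ a test function. It is a
non-zero $G_2$-invariant set of continuous functions. For $x\in X$, put
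$$
H_x=\{h\in H:\ w(g_1hx)=w(g_1x)\ \text{ for all } w\in W,\ g_1\in G_1\}.
$$
Since $W$ is $H$-invariant, $H_x$ is a subgroup, and
$H_{g_1hx}=hH_xh^{-1}$ for $g_1\in G_1$ and $h\in H$.

The conjugates $U_\ell$ of $U$ are indexed by the points $\ell$ of the
projective line $\mathbf P^1(k)$, and any two of them generate $H$. So $X$ is
the disjoint union of three $G_1\times H$-invariant sets: the set $X_0$ where
$H_x$ contains no $U_\ell$, the set $X_1$ where it contains exactly one, and
the set $X_2$ where $H_x=H$. The set of pairs $(x,\ell)$ with
$U_\ell\subset H_x$ is closed. Hence these three sets are Borel, and $X_0$ is
open.

\medskip
$\bullet$ \emph{The set $X_2$ is null.} For $w\in W$, the function
$\mathbf 1_{X_2}w$ is $H$-invariant. It is thus $S$-invariant, and so
orthogonal to $w$. Hence every $w\in W$ vanishes almost everywhere on $X_2$.
As $W$ is $G_2$-invariant and $X_2$ is $G_1$-invariant, the same holds for
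all $G$-translates of $w$. Since $W\ne\{0\}$ and $G$ is transitive on $X$,
the claim follows.

\medskip
$\bullet$ \emph{The set $X_1$.} There is an $H$-equivariant Borel map
$X_1\to\mathbf P^1(k)$. Suppose that a direct sum of spaces $L_2(X_1)$, for
varying $\La$, contains almost $H$-invariant unit vectors $f_n$. The images
of the measures $|f_n|^2dx$ then accumulate at an $H$-invariant probability
measure on $\mathbf P^1(k)$. No such measure exists.

\medskip
$\bullet$ \emph{The set $X_0$.} Let $x\in X_0$. As $U\not\subset H_x$, there
are $w\in W$, $b_0\in k$ and $y=g_1x$ with $w(u(-b_0)y)\neq w(y)$. If
$\alpha$ is supported close enough to $1$, the continuous function $f=Dw$
does not vanish at $y$.

Let $\Omega\subset X$ be compact and $z\in Z(G)$. We apply
Lemma~\ref{Lem-Escape} with $\N=B(L_2(X))$, with $B$ of rank one, and with
$q=\mathbf 1_{z\Omega'}$, where $\Omega'=\bigcup_{|b|\le1}u(b)\Omega$. In
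view of Lemma~\ref{Lem-Kernel}, this gives
$$
\|\mathbf 1_{z\Omega}\,\pi(a^n)f\|^2
\le C\int_{|b|\le1}\|\mathbf 1_{z\Omega'}\,\pi(u(b)a^n)f\|^2\,db
\le C'2^{-n},
$$
with $C'$ independent of $n$ and $z$. So $y$ has a neighbourhood $O$ such
that $\vol(a^nO\cap z\Omega)\le C_\Omega2^{-n}$ for every compact $\Omega$.
Since $g_1$ commutes with $a$, the same is true of $x$. By compactness, for
every compact $\Omega\subset X_0$,
$$
\vol(a^n\Omega\cap z\Omega)\le C_\Omega\,2^{-n}
\qquad\text{for all } n\ge1,\ z\in Z(G).
$$
By the Cartan decomposition, $H=\bigcup_{n\ge1}Z_H\,\mathcal Ka^n\mathcal K$
for a compact set $\mathcal K$. Write $\bar h$ for the image of $h$ in
$SL_2(k)$, and define $c>0$ by $|t_0|^c=1/2$. We conclude that
\begin{equation}\label{e:decay}
|\langle\pi(h)\varphi,\varphi\rangle|\le C_\varphi\,\|\bar h\|^{-c}
\qquad\text{for all }\varphi\in C_c(X_0),\ h\in H.
\end{equation}
The constant $C_\varphi$ depends on $\La$, but the exponent $c$ does not.

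Fix $r\ge2$ such that $\bar h\mapsto\|\bar h\|^{-c}$ belongs to
$L_r(SL_2(k))$, and let $r'$ be the conjugate exponent. Fix a symmetric
probability density $\nu\in C_c(H)$ whose support generates $H$, and let
$\bar\nu$ be its image on $SL_2(k)$. As $SL_2(k)$ is not amenable,
$\|\bar\nu^{*n}\|_2\le C\theta^n$ for some $\theta<1$. By \eqref{e:decay} and
H\"older's inequality,
$$
|\langle\pi(\nu)^n\varphi,\varphi\rangle|
\le C'_\varphi\|\bar\nu^{*n}\|_{r'}
\le C'_\varphi\|\bar\nu^{*n}\|_2^{2/r}\le C''_\varphi\,\theta^{2n/r}.
$$
So the spectral measure of $\varphi$ for the self-adjoint operator $\pi(\nu)$
is supported in $[-\theta^{2/r},\theta^{2/r}]$. Since $C_c(X_0)$ is dense,
$\pi(\nu)$ has norm at most $\theta^{2/r}<1$ on $L_2(X_0)$. This bound does
not depend on $\La$. As $L_2(X)=L_2(X_0)\oplus L_2(X_1)$, the proof is
complete.\bsq

\section{Arithmetic groups of higher rank}\label{S:Arith}

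We use two standard facts about a representation $\sigma$ of a lattice $\Ga$
in $G$ (see \cite[E.3, F.3]{BHV}). If $\sigma$ has almost invariant vectors,
so does $\Ind_\Ga^G\sigma$. If $\sigma$ has no non-zero invariant vector,
neither does $\Ind_\Ga^G\sigma$. Applying them to the complement of
$\sigma^\Ga$, we see that
\begin{equation}\label{e:ind}
\text{if $G$ is rigid for $\Ind_\Ga^G\sigma$, then $\Ga$ is rigid for
$\sigma$.}
\end{equation}

Assume that $\GG$ is simply connected, and let $\mathbf A$ be the ring of
ad\`eles of $F$. Let $G$ be the product of the non-compact groups $\GG(F_v)$
for $v\in\Sigma$; it is of semisimple type. Let $\Ga_0$ be a congruence
$\Sigma$-arithmetic subgroup, viewed as a lattice in $G$. Clozel's theorem
\cite[Th\'eor\`eme 3.1]{Clozel} states that a non-compact group $\GG(F_v)$
has no almost invariant vectors in $L_2^0(\GG(\mathbf A)/\GG(F))$. By strong
approximation, this space contains $L_2^0(G/\Ga_0)$. Hence
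\begin{equation}\label{e:clozel}
\text{no simple factor of $G$ has almost invariant vectors in
$L_2^0(G/\Ga_0)$.}
\end{equation}

\pfof{Theorems~\ref{Theo2} and \ref{Theo3}}
Both conclusions pass to quotient groups and to commensurable groups. For
\Tlp, see \cite[Theorem 6]{BO}. For Theorem~\ref{Theo3}, the usual argument
for \PT\ applies, because tracial representations are stable under taking
subrepresentations, restriction, and induction from subgroups of finite
index. So we can assume that $\GG$ is simply connected and that $\Ga=\Ga_0$.

If $G$ has only one simple factor, then $\Ga$ has \PT\ and we are done.
Otherwise, let $\sigma$ be either $\bigoplus_{\La\le\Ga}\la_{\Ga/\La}$ or a
tracial representation. In the first case,
$\Ind_\Ga^G\sigma=\bigoplus_\La\la_{G/\La}$. By \eqref{e:clozel},
Proposition~\ref{Pro-Main} applies with $G_2$ any simple factor and $G_1$ the
product of the others. So every simple factor, and hence $G$, is rigid for
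$\Ind_\Ga^G\sigma$. By \eqref{e:ind}, $\Ga$ is rigid for $\sigma$. This is
(QR) in the first case, and gives Theorem~\ref{Theo3} in the second.\bsq

\pfof{Corollary~\ref{Cor-Char}}
Let $\sigma$ be the GNS representation of a character of $\Ga$. Then
$\M=\sigma(\Ga)''$ is a finite factor. By the charmenability theorems of
\cite{BBHP,BBH}, either the character is supported on the amenable radical of
$\Ga$, or $\M$ is amenable. The amenable radical is central, by Zariski
density and the Tits alternative.

If $\M$ is amenable, then $\sigma\otimes\overline\sigma$ has almost invariant
vectors \cite[Theorem 5.1]{Connes}. This representation generates a
subalgebra of $\M\,\overline\otimes\,\overline\M$, so it is tracial. By
Theorem~\ref{Theo3}, it has a non-zero invariant vector. Hence $\sigma$ has a
finite dimensional subrepresentation, and the factor $\M$ is finite
dimensional.\bsq

We will need \eqref{e:clozel} for non-congruence subgroups as well (compare
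\cite{KS}).

\begin{lemma}\label{Lem-Strong}
Assume that $G$ has at least two simple factors, and let $\La$ be a subgroup
of finite index in $\Ga_0$. Then no simple factor of $G$ has almost invariant
vectors in $L_2^0(G/\La)$.
\end{lemma}

\pf Let $G_1$ be a simple factor and $G_2$ the product of the others. The
projection of $\Ga_0$ to $G_1$ is dense, by strong approximation. The same
holds for $\La$, since $G_1$ has no proper closed subgroup of finite index.
So the $G_2$-invariant functions on $G/\La$ are constant. Now apply
Proposition~\ref{Pro-Main}(i) to $\sigma=\la_{\Ga_0/\La}$.\bsq

\section{Proof of Theorem~\ref{Theo1}}\label{S:Theo1}

The first lemma is a variant of arguments in \cite[Section 5]{BO} and
\cite[Section 3]{Cor-FM}.

\begin{lemma}\label{Lem-Open}
Let $\Ga$ be a lattice in $G$, let $\La$ be a subgroup of $\Ga$, and let $N$
be a closed normal subgroup of $G$. If $(\la_{G/\La})^N\neq0$, then
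$L=\overline{\La N}$ is open in $Q=\overline{\Ga N}$, and
$(\la_{G/\La})^N\cong\la_{G/L}$.
\end{lemma}

\pf By convolution, the continuous functions are dense among the
$N$-invariant vectors. Lifted to $G$, they are right $L$-invariant. Choose
such a function $f$ with $|f(e)|>1$, and an open neighbourhood $O$ of $e$
with $|f|>1$ on $O^2$ and $O^{-1}O\cap\Ga=\{e\}$.

For $\ga\in\Ga\cap OL$, we have $|f|>1$ on $O\ga\La$. For distinct cosets
$\ga\La$, these subsets of $G/\La$ are disjoint and have the same positive
volume. So $\Ga\cap OL$ is a finite union of cosets $\ga_i\La$. As
$(\Ga\cap OL)N$ is dense in $Q\cap OL$, this open subset of $Q$ is covered by
the finitely many closed sets $\ga_iL$. Hence $L$ is open in $Q$.

In particular, $L$ is unimodular. By Weil's formula and the existence of $f$,
the volume of $L/\La$ is finite. Pulling back functions then identifies
$\la_{G/L}$ with $(\la_{G/\La})^N$.\bsq

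The second ingredient is the arithmeticity theorem of Caprace and Monod
\cite[Theorem 1.9]{CM}, of which we need the following part.

\begin{theorem}\label{Theo-CM}
Let $\Delta$ be a finitely generated irreducible lattice in a product $G$ of
two non-discrete locally compact groups. Assume that $\Delta$ has a faithful
Zariski dense representation in a semisimple group over $\RR$. Then the
amenable radical $R$ of $G$ is compact. Moreover, after replacing $G$ by a
subgroup of finite index, $G/R=G^+\times G^d$, where $G^d$ is discrete, $G^+$
is a product of simple algebraic groups over local fields, and the image of
$\Delta$ in $G^+$ is an arithmetic lattice.\bsq
\end{theorem}

It allows us to verify the hypothesis of Proposition~\ref{Pro-Main} with no
assumption on $G_1$.

\begin{lemma}\label{Lem-Gap}
Let $L$ be a connected Lie group with centre $Z$, such that $S=L/Z$ is
semisimple with trivial centre and no compact factor. Let $Q$ be a closed
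subgroup of finite covolume in $G=G_1\times L$, with dense projections to
both factors. Then $L_2^0(G/Q)$ has no almost $G_1\times Z$-invariant
vectors.
\end{lemma}

\pf In the first three steps, we assume that $Z$ is trivial. The groups
$Q\cap G_1$ and $Q\cap S$ are normal in $G$, by density. Dividing by their
product, we can assume that both are trivial. We can also assume that
$S\ne\{e\}$, since otherwise $G/Q$ is a point.

\medskip
$\bullet$ \emph{The group $Q$ is now discrete.} It injects continuously into
$S$, so it is a Lie group. The image of its Lie algebra is an ideal, by
density. So $Q^0$ is the graph of a continuous injective homomorphism
$j:S_0\to G_1$, where $S_0$ is a product of simple factors of $S$.

No simple factor of $S_0$ has relatively compact image under $j$. The
Howe--Moore theorem \cite{HM}, applied to $L_2(G_1)$, shows that $j$ is
proper. Thus $j(S_0)$ is closed, and it is normal in $G_1$ by density.
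Conjugation on $j(S_0)$ and on $S_0$ defines homomorphisms
$c_1:G_1\to\Aut(S_0)$ and $c_2:S\to\Aut(S_0)$, and $c_1(q_1)=c_2(q_2)$ for
$(q_1,q_2)\in Q$. The map $(g_1,g_2)Q\mapsto c_2(g_2)c_1(g_1)^{-1}$ sends the
measure of $G/Q$ to a probability measure on $\Aut(S_0)$ which is invariant
under left translation by $S_0$. Hence $S_0$ is compact, and so trivial.

\medskip
$\bullet$ \emph{We can assume that $Q$ is finitely generated.} Let $O$ be an
open almost connected subgroup of $G_1$. Then $Q_O=Q\cap(O\times S)$ is a
lattice in $O\times S$. Modulo a compact normal subgroup, $O\times S$ is a
Lie group with finitely many components, so $Q_O$ is finitely generated
\cite[6.18, 13.21]{Rag}. By \cite{BG}, a dense subgroup of $S$ contains a
finitely generated dense subgroup. So $Q_O$ lies in a finitely generated
subgroup $Q'$ of $Q$ with dense projection to $S$.

The closure $G_1'$ of the projection of $Q'$ to $G_1$ contains $O$, and
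$Q'=Q\cap(G_1'\times S)$. Any open subgroup of $G$ containing $S$ is
transitive on $G/Q$, because $SQ$ is dense. So $G/Q=(G_1'\times S)/Q'$, and
we can replace $(G_1,Q)$ by $(G_1',Q')$.

\medskip
$\bullet$ \emph{The gap.} Since $Q\cap S$ is trivial, $G_1$ is not discrete,
and Theorem~\ref{Theo-CM} applies. As in the previous step, passing to an
open subgroup of finite index does not change $G/Q$. We have $R\subset G_1$.
Also $G^d\subset G_1/R$, since $G^d$ centralizes $S$. The image $\Delta^+$ of
$Q$ in $G^+$ is discrete, so the image of $Q$ in $G/R$ meets $G^d$ in a
subgroup of finite index. As $Q$ injects into $S$, the group $G^d$ is finite.
Thus $G^+=G_1^+\times S$, where $G_1^+$ is the quotient of $G_1$ by a compact
normal subgroup. After averaging over that subgroup, it remains to show that
$G_1^+$ has no almost invariant vectors in $L_2^0(G^+/\Delta^+)$.

Up to finite index, $\Delta^+$ is a product of irreducible arithmetic
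lattices in subproducts of $G^+$. Both projections of $\Delta^+$ are dense,
so each subproduct contains a simple factor of $G_1^+$ and one of $S$. In
particular, each of these lattices is defined over a number field. The
product of the simply connected covers has an open image in $G^+$ which
contains $S$, so it is transitive on $G^+/\Delta^+$. Therefore $G^+/\Delta^+$
is an equivariant quotient of a finite product of spaces as in
Lemma~\ref{Lem-Strong}. By that lemma, almost $G_1^+$-invariant functions,
pulled back to this product, are asymptotically constant in each variable.
Hence they are asymptotically constant.

\medskip
$\bullet$ \emph{The general case.} Let $\widetilde Q=\overline{QZ}$. Its
commutator subgroup lies in $Q$. So $\widetilde Q/Q$ is a group with finite
Haar measure, and is compact. By the previous steps, applied to
$\widetilde Q/Z$, the group $G_1$ has no almost invariant vectors in
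$L_2^0(G/\widetilde Q)$.

Set $Q_1=\widetilde Q\cap G_1$ and $Q_2=\widetilde Q\cap L$. By the first
step, $Q_1\times Q_2$ is open in $\widetilde Q$. It contains $Z$, so
$\widetilde Q=Q(Q_1\times Q_2)$. The normal subgroup $Q_2/Z$ of $S$ is
perfect, so $Q_2\subset QZ$. Hence $\widetilde Q=QN$, where $N=Q_1\times Z$
is normal in $G$.

The group $N\cap Q$ is normalized by $Q$ and centralized by $L$, so it is
normal in $G$. Thus $N$ acts on $G/Q$ through the compact group
$N/(N\cap Q)\cong\widetilde Q/Q$. Averaging over this group would turn almost
$G_1\times Z$-invariant vectors in $L_2^0(G/Q)$ into almost $G_1$-invariant
vectors in $L_2^0(G/\widetilde Q)$, and there are none.\bsq

\pfof{Theorem~\ref{Theo1}}
$(i)\Longrightarrow(ii)$: The projection of $\Ga$ to $G_1$ is dense. So, in a
representation of $G_1$ on $\ell_p$ and in its dual, the two groups have the
same invariant vectors. The canonical complements therefore agree, and almost
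$G_1$-invariant vectors are almost $\Ga$-invariant.

\medskip
\n $(ii)\Longrightarrow(i)$: Let $G=G_1\times G_2$ and
$\pi=\bigoplus_{\La\le\Ga}\la_{G/\La}$. By \eqref{e:ind}, it suffices to show
that $G$ is rigid for $\pi$.

Choose a compact normal subgroup $K$ of $G_2$ such that $G_2/K$ is a Lie
group. Let $R$ be the radical of $G_2/K$. In a Levi factor, let $S_c$,
$S_{nc}$ and $S_{nh}$ be the products of the compact, the non-compact, and
the non-compact Kazhdan simple factors, respectively. Set
$R_T=\overline{S_{nh}[S_{nc},R]}$. By \cite[Theorem 1.3]{Cor-Rel}, this is a
normal subgroup and the pair $(G_2/K,R_T)$ has relative \PT. As $K$ is
compact, the preimage $N$ of $R_T$ in $G_2$ is rigid for $\pi$.

Let $L=G_2/N$, with centre $Z$. The image of $S_{nc}$ in $L$ commutes with
the image of $RS_c$, and so is normal. The quotient of $L$ by its closure is
connected, solvable-by-compact and minimally almost periodic, hence trivial.
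So the image of $S_{nc}$ is dense and that of $RS_c$ is central. It follows
that $L/Z$ is semisimple with trivial centre and no compact factor. Moreover,
if $\widetilde S$ is the universal cover of $S_{nc}$, the homomorphism
$$
(G_1\times Z)\times\widetilde S\longrightarrow G_1\times L
$$
is surjective.

Let $Q$ be the closure of the image of $\Ga$ in $G_1\times L$. By
Lemma~\ref{Lem-Open}, $\pi^N$ is a direct sum of quasi-regular
representations of $G_1\times L$ associated to open subgroups of $Q$. By
Lemma~\ref{Lem-Gap}, Proposition~\ref{Pro-Main}(ii) applies to the preimage
of $Q$ in $(G_1\times Z)\times\widetilde S$. As $\widetilde S$ has dense
image in $L$, it shows that $L$ is rigid for $\pi^N$. Hence $G_2$ is rigid
for $\pi$.

Finally, $\overline{\Ga G_2}=G$. By Lemma~\ref{Lem-Open} again, $\pi^{G_2}$
is a direct sum of quasi-regular representations of $G_1$ associated to open
subgroups. Since $G_1$ satisfies (QR), $G$ is rigid for $\pi^{G_2}$, and
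therefore for $\pi$.\bsq

\pfof{Corollary~\ref{Cor-Lie}}
Write the universal cover of $G$ as $G_1\times G_2$, with both factors
non-trivial. The preimage of $\Ga$ is an irreducible lattice in this product.
The group $G_2$ is minimally almost periodic, and $G_1$ has \Tlp\ by
\cite[Corollary 3]{BO}. By Theorem~\ref{Theo1}, the preimage has \Tlp, and so
does its quotient $\Ga$. Properties $(\tau)$ and FM follow from (QR). For
these lattices, FM implies FW by \cite[Theorem 1.11]{Cor-FM}.\bsq

\end{document}
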